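\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}\def\E{{\mathbb E}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\AA{{\mathbf A}}
\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cG{{\mathcal G}}\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}\def\cR{{\mathcal R}}\def\cX{{\mathcal X}}
\def\fa{{\mathfrak a}}\def\fc{{\mathfrak c}}\def\fd{{\mathfrak d}}\def\fe{{\mathfrak e}}
\def\fm{{\mathfrak m}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}
\def\fC{{\mathfrak C}}\def\fM{{\mathfrak M}}\def\fP{{\mathfrak P}}
\def\dv{{\rm d}}\def\Br{{\rm Br}}\def\Brv{{{\rm Br}_{\rm vert}}}
\def\Gal{{\rm Gal}}\def\inv{{\rm inv}}\def\val{{\rm val}}

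\begin{document}

\title{Gowers norms, sieves and rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harpaz, Skorobogatov and Wittenberg proved that the vertical Brauer group
controls the everywhere locally soluble fibres of a pencil over $\Q$ whose
degenerate fibres lie over rational points and are split by abelian extensions.
We obtain the same conclusion over every number field, with no abelian hypothesis,
and we allow in addition any number of non-split fibres over quadratic points,
provided that their defects add up to at most $3/10$. Alternatively,
one quadratic fibre can be arbitrary if the total defect of the others is
small. In both cases the number and the splitting fields of the degenerate
fibres over rational points are unrestricted.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\pi:X\to\P^1$ be a pencil of varieties over a number field $k$, each fibre
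of which has a component of multiplicity one. If an adelic point of $X$ is orthogonal to
the vertical Brauer group, one expects to be able to approximate its image by a point of
$\P^1(k)$ whose fibre is everywhere locally soluble. Harpaz, Skorobogatov and
Wittenberg \cite[Thm.~3.1]{HSW} deduced this from the theorem of Green, Tao and
Ziegler when $k=\Q$ and the non-split fibres lie over rational points and are
split by abelian extensions.

The abelian hypothesis was removed over $\Q$ by Harpaz and Wittenberg \cite{HW},
using work of Matthiesen \cite{M} and of Browning and Matthiesen \cite{BM}.
Kai \cite{Kai} extended the theorem of \cite{HSW} to number fields.
Achenjang and Woo \cite{AW}, building on Green and Sawhney \cite{GS}, added one
fibre over an imaginary quadratic point when $k=\Q$, with a restriction on
the splitting fields. For pencils with at most three non-split geometric fibres see \cite{HWW}.

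A second line of work, due to Irving \cite{I}, Browning and Schindler \cite{BS} and
Shute \cite{Sh}, uses sieves of small dimension. Define the {\em defect}
$\kappa_m$ of the fibre over a closed point $m$ as the proportion of elements of the
Galois group of $k(m)$ that fix no geometric component of multiplicity one.
The dimension of the sieve is then $\sum_m\kappa_m$, the invariant of Loughran and Smeets
\cite{LS}. Shute treats norm equations with arbitrarily many quadratic factors (and certain cubic ones). But
every fibre counts towards the dimension, so for a given norm form the number of
linear factors is bounded too.

We show that the rational points can be left out of this sum. Suppose that $\kappa_m=0$
whenever $\deg m\geq3$. Theorem~\ref{main} gives the expected statement,
over every number field, as soon as
$$\sum_{\deg m=2}\kappa_m\leq 3/10 .$$
It also gives it when one quadratic fibre is arbitrary and the total defect of
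the other quadratic fibres is below a constant that depends only on a splitting
field of that fibre. This contains Theorems~3.1 and~3.3 of \cite{HSW}, their
extension in \cite{Kai}, and Theorem~B of \cite{AW}. For example, the smooth proper models of
$$N_{\Q(\sqrt[7]{2})/\Q}({\bf x})=c\,(t^2+1)(t^2-2)(t-e_1)\cdots(t-e_n)$$
satisfy the Hasse principle and weak approximation for all $n$, all $c\in\Q^*$ and all $e_i\in\Q$.

The expected statement for all pencils, or even for all pencils whose
non-split fibres lie over points of degree at most~$2$, is not proved here.
Unlike \cite{HW,HWW}, we also do not treat Brauer--Manin obstructions in the fibres.

The proof runs a sieve on the quadratic forms inside a set on which all
the linear forms already take suitable values. In Section~\ref{one} we construct a Gowers
uniform weight supported on products of split primes. In Section~\ref{two} we show
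that products of these weights have a level of distribution which does not depend
on the number of linear forms. For this we insert an extra
modulus into the bilinear argument of Green and Sawhney.
The sieve is carried out in Section~\ref{three}. The main theorem is proved
in Section~\ref{fib} and applied to norm equations in Section~\ref{five}.

\section{A corollary of the inverse theorem for the Gowers norms}\label{one}

Let $O$ be the ring of integers of $k$ and let $D=[k:\Q]$. For a number field $E$
we give $E_\infty=E\otimes\R$ the Lebesgue measure for which $O_E$ has covolume~$1$.
We write $|y|$ for the largest absolute value of a conjugate of $y$,
$|\fa|$ for the norm of an ideal, and $\dv(\cdot)$ for the number of ideal divisors.
The parameter $T$ tends to infinity, and
$$N=T^D,\qquad \cL=\log N,\qquad z=\exp(\cL^{1/3}),\qquad Z=\exp(\cL^{2/3}).$$
Unless we say otherwise, implied constants may depend on the data fixed before $T$.
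The notation $U\lesssim V$ means $U\ll\cL^{O(1)}V$.

The following facts will be used freely. Every non-zero ideal $\fa\subset O_E$ can be written
as $\xi\fc$, where $\fc\supset O_E$ belongs to a fixed finite set of fractional ideals and $\xi$
is {\em balanced}, that is, its conjugates have comparable sizes. So $\fa$ has a
basis of vectors of length $\asymp|\fa|^{1/[E:\Q]}$, and its points in larger regions
are counted by volume. An ideal has $\lesssim1$ generators of size $N^{O(1)}$, whence
$\sum_{0<|y|\leq H}\dv(y)^C\lesssim H^{[E:\Q]}$ for $1\leq H\leq N^{O(1)}$.
Finally, we need the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}.
For the primes of norm up to $y$ it provides upper and lower bound weights
$|\lambda^\pm_\fd|\leq1$, supported on $|\fd|\leq y^s$, whose main terms are the expected product times
$1+O(e^{-s})$. The implied constant depends only on the constants in the dimension condition.

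For a function $f$ on $O$ supported on $|a|\ll T$ we put
$$\|f\|_{U^t}^{2^t}=N^{-t-1}\sum_{a\in O,\ h\in O^t}\ \prod_{\omega\in\{0,1\}^t}f(a+\omega\cdot h),$$
with the usual conjugations if $f$ is complex. The letter $\Theta$ denotes a quantity
$\exp((\log\cL)^{C})$, where the constant $C$ may change from one occurrence to the next.
In a conclusion, $C$ depends on the constants in the hypotheses.
A {\em cell} is the intersection of a box with a residue class modulo a positive integer
$q\leq\Theta$. A nilsequence $\phi(a)=\Phi(g(a)\Gamma)$ on a lattice, in the sense of \cite[\S2]{L},
is {\em tame} if it has degree $O(1)$, dimension $(\log\cL)^{O(1)}$, and complexity and
Lipschitz norm at most $\Theta$. A real polynomial $P$ on a lattice with a fixed basis is
{\em major at scale} $H$ if, for some positive integer $q\leq\Theta$, each coefficient of
$qP$ of degree $i\geq1$ is within $\Theta H^{-i}$ of an integer.

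\begin{theorem}[Leng, Sah, Sawhney \cite{LSS}]\label{lss}
Let $t$ be fixed. If $|f|\leq\Theta$ and $\|f\|_{U^t}\geq1/\Theta$, then
$|\sum_af(a)\phi(a)|\geq N/\Theta$ for a tame nilsequence $\phi$ with $|\phi|\leq1$.
\end{theorem}

This is stated over $\Z$ in \cite{LSS}. One passes to $O\cong\Z^D$ by the homomorphism
$(a_i)\mapsto\sum a_i\lceil CT\rceil^{i-1}$, which is injective on the relevant
box when $C$ is large.

\begin{theorem}[Leng \cite{L}]\label{leng}
Let $\phi=\Phi(g(\cdot)\Gamma)$ be a tame nilsequence on a nilmanifold $G/\Gamma$ of step $j\geq1$.
\begin{enumerate}
\item Up to any prescribed uniform error $1/\Theta$, $\phi$ is a sum of at most $\Theta$ tame
nilsequences, each of which has step less than $j$ or has a non-zero vertical frequency of size at most $\Theta$.
\item Suppose that $\phi$ has such a frequency $\zeta$, and that its mean over a cube of side
$H\geq N^c$, with $c>0$ fixed, is at least $1/\Theta$ in modulus. Then there are at most $\dim G$ horizontal characters
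$\eta_i$ of size at most $\Theta$ such that $\zeta$ kills all commutators of $j$ elements of
$\bigcap\ker\eta_i$, and each $\eta_i\circ g$ is major at scale $H$.
\item If such characters exist, then a box of side $O(H)$ about the origin can be cut into at most $\Theta$ cells on each of
which $\phi$ agrees, up to any prescribed error $1/\Theta$, with a tame nilsequence of step less than $j$.
\end{enumerate}
\end{theorem}

Part (1) is the vertical Fourier expansion and part (2) is the main theorem of \cite{L}.
Part (3) is the usual consequence of the factorisation $g=\varepsilon g'\gamma$ of
\cite[Lemma~A.1]{L}. One freezes the smooth factor $\varepsilon$ and the periodic factor
$\gamma$ on each cell and divides by $\ker\zeta$. These results are used in the same way in \cite{Kai}.

Let $L/K$ be an extension of number fields. Choose a non-zero smooth function $w\geq0$
on $L_\infty^*$ which depends only on the absolute values of the coordinates, is invariant
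under $\prod_{v|\infty}\R_{>0}\subset K_\infty^*$, and has compact support modulo this group.
By the uniqueness of Haar measure we can scale $w$ so that $N_{L/K}$ maps
$w(y)\,dy$ to Lebesgue measure on $N_{L/K}(L_\infty^*)$. If $L=K$, then $w=1$.

The next statement is a quantitative relative of the results of \cite{BM,M}.

\begin{prop}\label{unif}
Let $L/k$ be a finite Galois extension and let $J\subset N_{L/k}(L_\infty^*)$ be a compact box.
Let $\fM$ be a non-zero ideal divisible by the ramified primes. Let $c\in O$ be prime to $\fM$ and such
that $c+\fM O_\fp$ consists of local norms from $L$ for each $\fp\mid\fM$.
Let $f^\sharp$ be the indicator function of the set of $a\in TJ\cap(c+\fM)$ with no prime factor of norm less than $z$.

For all $t,A\geq2$ there is a constant $B\geq1$ such that for large $T$ there is a function $f$ with
$$0\leq f\leq\cL^Bf^\sharp,\qquad \|f-f^\sharp\|_{U^t}\leq\cL^{-AB},$$
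supported on elements whose prime factors all split completely in $L$.
\end{prop}

{\em Proof. Step} 1. Let $E$ be $L$ or $k$, and put $Y=T^{1/[E:k]}$. Call a prime of $E$ small if it
lies over a prime of $k$ of norm less than $z$. Let $V_E=\prod(1-1/|\fP|)$, over
the small primes, and let $i_E$ be the index of $N_{E/k}(\widehat O_E^*)$ in $\widehat O^*$. Put
$$f_E(a)=\frac{V_k}{i_EV_E}\,f^\sharp(a)\sum_{y\in O_E,\ N_{E/k}(y)=a}w(y).$$
Then $f_k=f^\sharp$ and $f_L(a)\lesssim\dv(a)^{O(1)}$.

When we sum over a cell $\cC$ we may subdivide it and assume that it lies in $TJ\cap(c+\fM)$,
that its modulus $q$ lies in $\fM$, and that its residue class is invertible.
For $|\phi|\leq\Theta$, inclusion--exclusion gives
\begin{equation}\label{typeI}
\sum_{a\in\cC}f_E(a)\phi(a)=\frac{V_k}{i_EV_E}\sum_{|\fd|\leq Z}\mu(\fd)
\sum_{y\in\fd,\ N_{E/k}(y)\in\cC}w(y)\phi(N_{E/k}(y))+O(Nz^{-1/2}),
\end{equation}
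where $\fd$ runs over products of small primes. Indeed, $\fd$ contains $O(N/|\fd|)$
relevant elements, and $\sum_{|\fd|>Z}\mu(\fd)^2/|\fd|\lesssim Z^{-1/\log z}=1/z$ by Rankin's trick.

Take $\phi=1$ and count by volume. The image of the norm map
$(O_E/q)^*\to(O/q)^*$ has index $i_E$ and contains the class of $\cC$. Hence (\ref{typeI})
equals $V_k\,{\rm vol}/\#(O/q)^*+O(Nz^{-1/2})$, where ${\rm vol}$ is the volume of the box of $\cC$.
The main term does not depend on $E$.

{\em Step} 2. We claim that for every cell, every tame $\phi$ and every choice of $\Theta$,
\begin{equation}\label{orth}
\Big|\sum_{a\in\cC}(f_L-f_k)(a)\phi(a)\Big|\leq N/\Theta
\end{equation}
when $T$ is large. We use induction on the step $j$ of $\phi$; the case $j=0$ is Step~1.
By Theorem~\ref{leng}(1) we can assume that $\phi$ has a non-zero vertical frequency.

Suppose that (\ref{orth}) fails. Then (\ref{typeI}) is at least $N/\Theta$ in modulus for one of the two fields $E$.
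Write $\fd=\xi\fc$ as above. By the pigeonhole principle there are $\fc$ and $H\ll Z$
such that, for at least $H^{[E:\Q]}/\Theta$ elements $\xi$ of size $\asymp H$,
the inner sum is at least $N/(\Theta|\fd|)$ in modulus.
Cut $\fc$ into residue classes modulo $q$ and cubes of side $Y/(H\Theta)$, on which
$w(\xi y)$ is nearly constant, and discard the cubes that meet the boundary of the region of summation.
On one of the pieces the mean of $\phi(N_{E/k}(\xi y))$ is at least $1/\Theta$ in modulus.

As a function of $y$ this is a tame nilsequence on the same nilmanifold, with the degree
multiplied by $[E:k]$. Apply Theorem~\ref{leng}(2) and undo the affine change of variables.
We obtain characters $\eta_i$ such that the polynomials
$y\mapsto\eta_i(g(N_{E/k}(\xi y)))$ are major at scale $Y/H$. There are at most $\Theta$
possible families $(\eta_i)$, so we can assume that the family does not depend on $\xi$.

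Let $P$ be a homogeneous component of positive degree of some $\eta_i\circ g$. Put $R=P\circ N_{E/k}$ and let $e$ be its degree.
We know that $R(\xi y)$ is major at scale $Y/H$, and we show that $R$ is major at scale $Y$.
If $H\leq\Theta$, replace $y$ by $N_{E/\Q}(\xi)\xi^{-1}y$.
Otherwise put $y=1$. For some $q\leq\Theta$ and a proportion $1/\Theta$ of all $\xi$ of size $O(H)$,
the number $qR(\xi)$ is then within $\Theta(H/Y)^e$ of an integer.
By the Erd\H os--Tur\'an and Weyl inequalities we can enlarge $q$ so that $qR$ is the sum of
an integral form and a form $R'$ with coefficients at most $\Theta H^{-e}$.
Thus $R'(\xi)$ is within $\Theta(H/Y)^e$ of one and the same integer for a proportion $1/\Theta$
of the $\xi$. Lagrange interpolation, in one variable at a time, bounds the coefficients of $R'$ by $\Theta Y^{-e}$, as required.

The linear map $P\mapsto P\circ N_{E/k}$ is injective and defined over $\Q$, so $P$ is major
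at scale $T$. Hence so is each $\eta_i\circ g$. Since $\sum(f_L+f_k)\ll N$,
Theorem~\ref{leng}(3) and the inductive hypothesis now give (\ref{orth}), a contradiction.

{\em Step} 3. We show that $\|f_L-f_k\|_{U^t}\leq1/\Theta$ for every $\Theta$.
As $f_L$ is not bounded by $\Theta$, we use densification, as in \cite{TT}.
Let $(u_\omega)$ be functions supported in $TJ$, with $N^{-1}\sum|u_\omega|^{2^t}\leq\Theta$,
whose Gowers inner product is at least $1/\Theta$ in modulus. For a given $\omega$ this product is, up to conjugation,
$N^{-1}\sum u_\omega\bar v$, where $v$ is supported in $TJ$ and $|v|\leq\Theta$ by H\"older's inequality.
So $N^{-1}\sum|v|^2\geq1/\Theta$. This sum is the inner product with $v$ in place of $u_\omega$,
and the Gowers--Cauchy--Schwarz inequality gives $\|v\|_{U^t}\geq1/\Theta$.
By Theorem~\ref{lss} we can replace $u_\omega$ by the restriction to $TJ$ of a tame nilsequence
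and keep the inner product above $1/\Theta$.

Suppose that $\|f_L-f_k\|_{U^t}>1/\Theta$. Start with all $u_\omega=f_L-f_k$, make this replacement for each $\omega\neq0$, and then fix $h$.
A product of $2^t-1$ translates of tame nilsequences is tame, so we contradict (\ref{orth}).

{\em Step} 4. Put $f(a)=f_L(a)$ if $f_L(a)\leq\cL^B$ and all prime factors of $a$ split completely,
and $f(a)=0$ otherwise. If $f_L(a)\neq0$ and $\fp\mid a$ does not split completely, then $\fp^2\mid a$
and $|\fp|\geq z$. There are $O(N/z)$ such $a$. Hence for every $m$ there is a constant $C_m$, independent of $B$, with
$$\|f_L-f\|_{U^t}^{2^t}\ll N^{-1}\sum(f_L-f)^{2^t}\ll\cL^{C_m}(\cL^{-mB}+z^{-1/2}).$$
Take $m=2^t(A+1)$ and then $B>C_m+1$. $\Box$

\section{The level of distribution}\label{two}

\subsection{Concatenation}
For a real function $f$ on $O$ and probability measures $\mu_1,\ldots,\mu_s$ on $O$ put
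$$[f;\mu_1,\ldots,\mu_s]=\frac1N\sum_{a\in O}\ \E\prod_{\omega\in\{0,1\}^s}
f(a+h_1^{\omega_1}+\ldots+h_s^{\omega_s}),$$
where the $h_j^0,h_j^1$ are independent with law $\mu_j$. Each term of the sum over $a$ is non-negative.
In this subsection $|f|\leq1$, the measures are symmetric, and $f$ and the measures are supported on $|a|\ll T$.
The following theorem is from \cite[\S6]{KKL}; for the version with measures see \cite[\S5]{GS}.
It passes from $\Z$ to $O$ as before.

\begin{theorem}[Kravitz, Kuca, Leng]\label{kkl}
Let $s\geq1$ and let $l$ be a power of $2$. There is an integer $m=m(s,l)$ with the following property.
Let the measures $\mu_{j,\omega}$ depend on a random element $\omega$ of a finite set, and suppose that
$\E[f;\mu_{1,\omega},\ldots,\mu_{s,\omega}]\geq\delta$, where $0<\delta\leq1/2$. Then, for independent copies $\omega_1,\ldots,\omega_m$ of $\omega$,
$$\E\big[f;(\mu_{j,\omega_{i_1}}*\cdots*\mu_{j,\omega_{i_l}})_{j\leq s,\ i_1<\ldots<i_l\leq m}\big]\gg\delta^{O(1)}.$$
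\end{theorem}

Call a random element $W$ of $O$ {\em spread at scale} $H$ if $|W|\ll H$, if
$\Pr(W=0)\ll N^{-c}$ for a fixed $c>0$, and if $\Pr(W=y)\lesssim\dv(y)^{O(1)}H^{-D}$ for $y\neq0$.
A product of two independent spread elements is spread at the product of their scales.

Consider the following data, depending on $\omega$ in a finite set: a lattice $\Lambda_\omega\subset k^2$,
linear forms $\psi_0,\ldots,\psi_s$ on $k^2$, and functions $u_j:k\to[-1,1]$. Extend $f$ by zero to $k$ and put
$$\Sigma_\omega=\sum_{x\in\Lambda_\omega}f(\psi_0(x))\prod_{j=1}^su_j(\psi_j(x)).$$
Assume that the summand vanishes unless $|x|\ll H$. Assume that a ball of radius $O(H)$ contains
$O(M_\omega)$ points of $\Lambda_\omega$ and $O(m_\omega)$ points of $\Lambda_\omega\cap\ker\psi_0$.
Put $M=\sum M_\omega$ and give $\omega$ the probability $M_\omega/M$.
For each $\omega$ and $j\geq1$ let $h_j,h_j'$ be independent copies of a symmetric random element of
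$\Lambda_\omega\cap\ker\psi_j$, with $|h_j|\ll H$, $\psi_0(h_j)\in O$ and $|\psi_0(h_j)|\ll T$.

\begin{lemma}\label{vn}
Suppose that $N\sum m_\omega\lesssim M$ and that each $\psi_0(h_j-h_j')$, with $\omega$ random, is spread at scale $T$.
Then $\sum|\Sigma_\omega|\lesssim M\|f\|_{U^t}^c$, where $t$ and $c>0$ do not depend on $T$, $f$ or the $u_j$.
\end{lemma}

{\em Proof.} Let $\mu_{j,\omega}$ be the law of $\psi_0(h_j)$ and put
$\delta_\omega=[f;\mu_{1,\omega},\ldots,\mu_{s,\omega}]=N^{-1}\sum_a\Phi_\omega(a)$, where
$\Phi_\omega(a)\in[0,1]$ is the expectation in the definition.
Replace $x$ by $x+h_1+\ldots+h_s$ and average. The factor $u_j$ does not depend on $h_j$, so
$s$ applications of the Cauchy--Schwarz inequality give
$|\Sigma_\omega|\leq\sum_{|x|\ll H}\Phi_\omega(\psi_0(x))^{2^{-s}}$. Moreover,
$$\sum_{|x|\ll H}\Phi_\omega(\psi_0(x))\ll\min(M_\omega,Nm_\omega\delta_\omega)\leq(M_\omega\delta_\omega)^{1/2}(Nm_\omega)^{1/2}.$$
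By H\"older's inequality $\sum|\Sigma_\omega|\lesssim M\delta^{2^{-s-1}}$, where $\delta=\min(1/2,\E\delta_\omega)$.

Apply Theorem~\ref{kkl}. Let $\delta'$ be the lower bound that it gives and let $\nu_1,\ldots,\nu_e$ be the
convolutions that appear. For each $i$, the number $\E\|\nu_i\|_2^2$ is the probability that $l$ independent copies of a spread
element $W$ add up to zero. In that event either all of them vanish or at least two do not. Hence
$$\E\|\nu_i\|_2^2\leq\Pr(W=0)^l+l^2\sum_{y\neq0}\Pr(W=y)^2\lesssim1/N$$
if $l$ is large. By Markov's inequality there is an outcome with
$[f;\nu_1,\ldots,\nu_e]\gg\delta'$ and $N\|\nu_i\|_2^2\lesssim1/\delta'$ for all $i$.
The Cauchy--Schwarz inequality in the differences $h_i^1-h_i^0$ gives
$$[f;\nu_1,\ldots,\nu_e]\leq\|f\|_{U^{e+1}}^{2^e}\prod_i(N\|\nu_i\|_2^2)^{1/2}.$$
Therefore $\delta^{O(1)}\lesssim\|f\|_{U^{e+1}}$. $\Box$

\subsection{The weighted sequence}\label{setup}
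Let $e_1,\ldots,e_n\in k$ be distinct, with $n\geq2$. Let $\theta_1,\ldots,\theta_r$ be pairwise
non-conjugate elements of degree $2$ over $k$, and put $K_j=k(\theta_j)$.
Given $b_i\in k^*$ and $c_j\in K_j^*$, we write, for $x=(\lambda,\mu)\in k^2$,
$$\ell_i(x)=(\lambda-e_i\mu)/b_i,\qquad \iota_j(x)=(\lambda-\theta_j\mu)/c_j.$$
Let $\Lambda$ be the lattice of $x$ such that $\ell_i(x)\in O$ for all $i$.
We fix a non-zero ideal $\fM$, a point $x_0\in\Lambda$, boxes $J_i$ and Galois extensions $L_i/k$ with the following properties.
\begin{enumerate}
\item[(i)] At each $\fp\nmid\fM$ the $b_i$ and $c_j$ are units, the $e_i$ and the conjugates of the $\theta_j$ are
integral with distinct reductions, and $|\fp|\geq n+4r$. The primes above $\fM$ generate the class group of each $K_j$.
\item[(ii)] Proposition~\ref{unif} applies to $L_i$, $J_i$, $\fM$ and $\ell_i(x_0)$.
\item[(iii)] Each $\iota_j$ is integral on $x_0+\fM\Lambda$. The region
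$\cR=\bigcap\ell_i^{-1}(J_i)\subset k_\infty^2$ has positive volume, and each $\iota_j$ takes invertible values on it.
\end{enumerate}
With $f_i$ and $f_i^\sharp$ as in Proposition~\ref{unif}, put
$$F(x)=\prod_if_i(\ell_i(x)),\qquad F^\sharp(x)=\prod_if_i^\sharp(\ell_i(x)).$$
Both functions are supported on $T\cR\cap(x_0+\fM\Lambda)$.
Let $\cX_0$ be the volume of $T\cR$ divided by the covolume of $\fM\Lambda$, and let
$$\cX=\cX_0\prod_{\fp\nmid\fM,\ |\fp|<z}\Big(1-\frac1{|\fp|}\Big)\Big(1-\frac{n-1}{|\fp|}\Big)\gg N^2\cL^{-n}.$$
A quantity is {\em negligible} if it is $O(\cX\cL^{-3})$.

A {\em modulus} $\fe$ is a finite set of primes $\fP$ of $K_1\times\cdots\times K_r$, of degree $1$ over $k$,
lying over distinct primes $\fp\nmid\fM$. We write $\fq(\fe)$ for the product of these $\fp$, and put
$$|\fe|=|\fq(\fe)|,\qquad \dv(\fe)=2^{\#\fe},\qquad g(\fe)=\prod_{\fp\mid\fq(\fe)}g(\fp),\qquad g(\fp)=\frac1{|\fp|+1-n}.$$
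A prime of $K_j$ {\em divides} $x$ if it divides $\iota_j(x)$. For $\fP\in\fe$ this confines $x$ to a line modulo $\fp$.
These lines are distinct from each other and from the kernels of the $\ell_i$.
Let $I_\fe(x)$ be $1$ if all $\fP\in\fe$ divide $x$, and $0$ otherwise.

Call $x$ {\em primitive} if it is non-zero modulo every $\fp\nmid\fM$.
The support of $F^\sharp$ contains $O(N^2/z)$ imprimitive points. On this support
$\dv(x)=\prod_j\dv(\iota_j(x))$ satisfies $\sum\dv(x)^C\lesssim N^2$, by H\"older's inequality.
Hence imprimitive points contribute negligibly to any sum whose terms are $\lesssim\dv(x)^{O(1)}$.

\begin{prop}\label{disp}
Fix $\epsilon>0$ and $C\geq1$. The functions $f_i$ can be chosen so that the following sums are negligible.
\begin{enumerate}
\item The sum $\sum_{|\fe|\leq N^{1-\epsilon}}c(\fe)\sum_xI_\fe(x)(F-F^\sharp)(x)$, whenever $|c(\fe)|\leq(\cL\dv(\fe))^C$.
\item For $k^2$ identified with $K=K_j$ by $\iota_j$, and for
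\begin{equation}\label{level}
1\leq Q\leq N^{-\epsilon}\min(U/N,N^2/U)^{1/2},
\end{equation}
the sum
$$\sum_\alpha\sum_{\beta\in\fc}\sum_{|\fe|\leq Q}c(\beta,\fe)I_\fe(\alpha\beta)(F-F^\sharp)(\alpha\beta),$$
whenever $|c(\beta,\fe)|\leq(\cL\dv(\beta\fc^{-1})\dv(\fe))^C$. Here $\alpha$ runs over any set of balanced
elements of $O_K$ of norm $\asymp U$, the fixed fractional ideal $\fc$ involves only primes above $\fM$, and
$\fe$ contains no prime of the factor $K_j$.
\end{enumerate}
\end{prop}

{\em Proof.} Take the same $t$, $A$ and $B$ in Proposition~\ref{unif} for all $i$; its proof allows this.
All exponents below are independent of $A$ and $B$. By the moment bound for $\dv(x)$,
the terms whose coefficient exceeds $\cL^{C'B}$ contribute negligibly if $C'$ is large.
Write $F-F^\sharp$ as a sum of $n$ products, each having a factor $f_i-f_i^\sharp$; by symmetry take $i=1$.
At the cost of a factor $\cL^{O(B)}$, we may now assume that the coefficients are bounded by $1$ and replace $F-F^\sharp$ by
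$$F^\flat(x)=f(\ell_1(x))\prod_{i\geq2}u_i(\ell_i(x)),\qquad f=\cL^{-B}(f_1-f_1^\sharp),\qquad 0\leq u_i\leq f_i^\sharp.$$
It is enough to show that the resulting sums are $\lesssim N^2\|f\|_{U^t}^c$ for suitable $t$ and $c>0$, since we can then take $A$ large.
Fix non-zero vectors $w_i\in\ker\ell_i$, sufficiently divisible for the integrality conditions below.

(1) Apply Lemma~\ref{vn} with $\omega=\fe$, $H=T$, $\psi_0=\ell_1$ and $\Lambda_\omega=\{x\in\Lambda:I_\fe(x)=1\}$.
This lattice has index $|\fe|$, contains $\fq(\fe)\Lambda$, and meets $\ker\ell_1$ in $\fq(\fe)(\Lambda\cap\ker\ell_1)$.
So we can take $M_\omega=N^2/|\fe|$ and $m_\omega=N/|\fe|$. For the form $\ell_i$ use the shift $yw_i$,
with $y$ uniform among the elements of $\fq(\fe)$ of size at most $T$.
Given $\fe$, the probability that $y-y'=v$ is $O(|\fe|/N)$, and it is zero unless $v\in\fq(\fe)$.
Since $\fe$ has probability at most $1/|\fe|$, the element $y-y'$ is spread at scale $T$.

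(2) Put $H=U^{1/2D}$ and $H'=T/H$. Then (\ref{level}) says that
$$Q\leq N^{-\epsilon}H'^D,\qquad Q^2\leq N^{-2\epsilon}(H/H')^D.$$
By (iii) we may restrict $\beta$ to the $\asymp H'^{2D}$ elements of $\fc$ whose conjugates are all $\asymp H'$.
Apply the Cauchy--Schwarz inequality in $\alpha$. The square of our sum is $\ll H^{2D}\sum_\omega|\Sigma_\omega|$, where
$\omega=(\beta,\beta',\fe,\fe')$ and
$$\Sigma_\omega=\sum_{\alpha\in\Lambda_\omega}F^\flat(\alpha\beta)F^\flat(\alpha\beta'),\qquad
\Lambda_\omega=\{\alpha\in O_K:I_\fe(\alpha\beta)=I_{\fe'}(\alpha\beta')=1\}.$$
Before doing so we discard the pairs $(\beta,\fe)$ with $\fq(\fe)$ not prime to $N_{K/k}(\beta)$, as they involve only imprimitive points.
Let $\fm=\fq(\fe)\cap\fq(\fe')$. For the remaining $\omega$, the lattice $\Lambda_\omega$ contains $\fm O_K$ and has index at least $|\fm|$.
We put the discarded $\omega$ back, with $\Lambda_\omega$ replaced by its sublattice $\fm O_K$.
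We can now take $M_\omega=H^{2D}/|\fm|$ for all $\omega$. Then $\beta$, $\beta'$ and $(\fe,\fe')$ are independent, and
$$N^2H'^{2D}\ll M\lesssim N^2H'^{2D}.$$
Since $H^{2D}M\lesssim N^4$, it remains to check the hypotheses of Lemma~\ref{vn} for $\psi_0(\alpha)=\ell_1(\alpha\beta)$.

The sum $\sum m_\omega$ counts pairs $(\omega,\alpha)$ with $\alpha\in\Lambda_\omega$, $|\alpha|\ll H$ and $\ell_1(\alpha\beta)=0$.
The number with $\alpha=0$ is $\lesssim H'^{4D}Q^2\leq NH'^{2D}$.
Now fix $\alpha\neq0$. As $Q\leq H'^D$, for each $\fe'$ the number of $\beta'$ is
$O(H'^{2D}/|\fe''|)$, where $\fe''$ is the part of $\fe'$ lying over primes that do not divide $N_{K/k}(\alpha)$.
So there are $\lesssim\dv(\alpha)^{O(1)}H'^{2D}$ pairs $(\beta',\fe')$.
Also $\alpha\beta=yw_1$, where $y$ lies in a fixed fractional ideal of $k$ and $0<|y|\ll T$.
All of $\alpha$, $\beta$ and $\fq(\fe)$ divide a fixed multiple of $y$. Summing over $y$ we get
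$\sum m_\omega\lesssim NH'^{2D}$, as required.

For the forms $\ell_i(\alpha\beta)$ with $i\geq2$ use the shifts $yw_i\bar\beta$, and for the forms $\ell_i(\alpha\beta')$ use
$yw_i\bar\beta'$. Here the bar is conjugation over $k$, and $y$ is uniform among the elements of $\fm$ of size at most $H/H'$.
As in (1), $y-y'$ is spread at scale $H/H'$. The images of the shifts under $\psi_0$ are
$$y\,\ell_1(w_i)N_{K/k}(\beta)\qquad\text{and}\qquad y\,\ell_1(w_i\beta\bar\beta').$$
So it is enough to show that the cofactors of $y$ are spread at scale $H'^2$. For the first, this is the divisor bound.
The second is linear in $\beta'$. Taking differences, we see that the number of pairs giving any one value is at most the number
of pairs of size $O(H')$, with $\beta\neq0$, giving the value $0$. For those, either $\beta'=0$ or $\beta\bar\beta'$ is a non-zero point of a fixed $k$-line.
By the divisor bound there are $\lesssim H'^{2D}$ such pairs. $\Box$

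\medskip

It is convenient to state the consequence in terms of a random model. Independently for each
$\fp\nmid\fM$, select at most one prime of degree $1$ above $\fp$, each with probability $g(\fp)$.
Let $I_\fe$ also denote the indicator of the event that all primes in $\fe$ are selected, so that $\E I_\fe=g(\fe)$.
Both in the model and on primitive points, $I_\fe I_{\fe'}$ equals $I_{\fe\cup\fe'}$ if $\fe\cup\fe'$ is a modulus, and $0$ otherwise.
A {\em weight of level} $Q$ is a sum $\sum_{|\fe|\leq Q}c(\fe)I_\fe$ with $|c(\fe)|\leq(\cL\dv(\fe))^{C}$, where $C$ is fixed in advance.

\begin{cor}\label{model}
For fixed $\epsilon>0$, the $f_i$ can be chosen so that
$$\sum_{x\ {\rm primitive}}F(x)\Psi(x)-\cX\,\E\Psi$$
is negligible in the following two cases.
\begin{enumerate}
\item $\Psi$ is a weight of level $N^{1-\epsilon}$.
\item $\Psi=\Psi'\sum_\fa I_\fa$, where $\Psi'$ is a weight of level $Q$ satisfying {\rm(\ref{level})},
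and $\fa$ runs over a set of moduli with $U<|\fa|\leq2U$, made of primes of one factor $K_j$ that do not occur in $\Psi'$.
\end{enumerate}
\end{cor}

{\em Proof.} Proposition~\ref{disp} allows us to replace $F$ by $F^\sharp$. In case (2) we write $\fa=\alpha\fc$ and
$\iota_j(x)=\alpha\beta$. A prime of $K_j$ occurring in $\Psi'$ divides $x$ if and only if it divides $\beta$,
so these primes go into the coefficient $c(\beta,\fe)$.

Now expand $\Psi$ as a combination of the $I_\fe$. Each lattice $\{I_\fe=1\}$ that occurs has a basis of length
$O(T^{1-\epsilon})$. In case (2) this is because it contains a fixed multiple of an ideal of $K_j$ of norm at most $2UQ^2\ll N^{2-2\epsilon}$.
Sift this lattice by the fundamental lemma with level $Z$. Modulo a prime $\fp\nmid\fM$ there are $(|\fp|-1)(|\fp|+1-n)$ vectors
on which no $\ell_i$ vanishes, and $|\fp|-1$ of them are divisible by a given $\fP$.
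For $|\fp|\geq z$ we have $1/|\fp|=g(\fp)(1+O(1/z))$. Hence
$\sum_xF^\sharp(x)I_\fe(x)=g(\fe)\cX(1+O(z^{-1/2}))$, and the errors add up to a negligible quantity. $\Box$

\section{A substitute for Schinzel's Hypothesis (H)}\label{three}

We say that a set $\cB$ of primes of a number field has {\em density} $\kappa$ if
$$\sum_{\fP\in\cB,\ |\fP|\leq y}\frac{\log|\fP|}{|\fP|}=\kappa\log y+O(1).$$
Chebotarev sets have their usual density in this sense.
The next statement will play the role of \cite[Prop.~2.1]{HSW}.

\begin{prop}\label{key}
To every number field $L'$ one can attach a constant $\varepsilon(L')>0$ so that the following holds.
Let $e_1,\ldots,e_n\in k$ be distinct and let $L_i/k$ be finite Galois extensions.
Let $\theta_1,\ldots,\theta_r$ be pairwise non-conjugate elements of degree $2$ over $k$, and let
$\cB_j$ be a set of primes of $K_j=k(\theta_j)$ of density $\kappa_j$. Assume one of the following.
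\begin{enumerate}
\item[(A)] $\kappa_1+\ldots+\kappa_r\leq3/10$.
\item[(B)] $\cB_1$ is the set of primes that do not split completely in a non-trivial Galois extension $L'/K_1$,
and $\kappa_2+\ldots+\kappa_r\leq\varepsilon(L')$.
\end{enumerate}
Let $S$ be a sufficiently large finite set of places. For $v\in S$ let $\tau_v\in k_v$ be different from the $e_i$ and
from the conjugates of the $\theta_j$. Suppose that
\begin{equation}\label{rec}
\sum_{v\in S}\inv_v(\chi,\tau_v-e_i)=0
\end{equation}
for all $i$ and all characters $\chi:\Gal(L_i/k)\to\Q/\Z$. In case {\rm(B)} suppose also that
\begin{equation}\label{rec2}
\sum_{v\in S}\sum_{v'\mid v}\inv_{v'}(\chi,\tau_v-\theta_1)=0
\end{equation}
for all $\chi:\Gal(L'/K_1)\to\Q/\Z$. Then there is $\tau\in k$ such that
\begin{enumerate}
\item $\tau$ is as close as we wish to $\tau_v$ for $v\in S$;
\item if $\fp\notin S$ and $\val_\fp(\tau-e_i)>0$, then $\fp$ splits completely in $L_i$;
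\item if $\fP$ is a prime of $K_j$ not above $S$ and $\val_\fP(\tau-\theta_j)>0$, then $\fP\notin\cB_j$.
\end{enumerate}
\end{prop}

{\em Proof. Step} 1. We first reduce to the situation of Section~\ref{setup}.
Adding points with $L_i=k$ we can assume that $n\geq2$. In case (A) we add a quadratic point if $r=0$, and
enlarge $\cB_1$ so that $\kappa=\sum\kappa_j$ is exactly $3/10$. In case (B) put $d=[L':K_1]$.
We shall take $\varepsilon(L')\leq1/2d$, so that $1/2\leq\kappa\leq1-1/2d$.

We require $S$ to contain the infinite places and the places ramified in our fields, to be large enough for
the conditions on $e_i$, $\theta_j$ and $|\fp|$ in (i), and to generate the class groups of the $K_j$ and of $L'$.
We are then free to add any finite set of primes to $S$, choosing $\tau_v$ so that all
$\tau_v-e_i$ and $\tau_v-\theta_j$ are units. This preserves the hypotheses, and (2) and (3) at the new places follow from (1).
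So we assume that $S$ contains all primes of norm up to a bound that is large in terms of the $e_i$, $\theta_j$, $\cB_j$ and $L'$.

Let $a$ be the id\`ele equal to $\tau_v-e_i$ for $v\in S$ and to $1$ elsewhere.
Let $\mathcal U$ be the group of id\`eles that are local norms from $L_i$ everywhere and units at the finite places,
and let $k'$ be the class field of $k^*\mathcal U$. By (\ref{rec}) the Artin symbol of $a$ is trivial on $k'\cap L_i$.
By Chebotarev's theorem there are infinitely many primes $\fq_i$ of degree~$1$ which split completely in $L_i$
and whose Frobenius in $k'$ is inverse to this symbol. The product of $a$ and a uniformiser at $\fq_i$ lies in
$b_i\mathcal U$ for some $b_i\in k^*$. In case (B) we construct $c_1\in K_1^*$ and a prime of $K_1$ in the same way from (\ref{rec2}).

Choose these auxiliary primes above distinct places outside $S$, and add those places to $S$. At each of them choose
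$\tau_v$ so that the corresponding $\tau_v-e_i$, or $\tau_v-\theta_1$, is a uniformiser at the auxiliary prime.
Again (2) and (3) at the new places follow from (1).
Now $\ell_i(\tau_v,1)$ is a local norm from $L_i$ for all $v\in S$, and a unit if $v$ is finite.
In case (B) the same holds for $\iota_1(\tau_v,1)$ and $L'$.

Let $\fM$ be a high power of the product of the finite places of $S$, and let $x_0\in\Lambda$ be congruent to the $(\tau_v,1)$ modulo $\fM\Lambda$.
Let $J_i$ be a small box about $(\ell_i(\tau_v,1))_{v\mid\infty}$.
For the remaining $c_j$ take $S$-units that make $\iota_j$ integral on $\Lambda$. Then (i), (ii) and (iii) hold.

Call a prime {\em bad} if it belongs to some $\cB_j$, has degree $1$ over $k$ and does not divide $\fM$.
If $x=(\lambda,\mu)$ is primitive, $F(x)>0$ and no bad prime divides $x$, then $\tau=\lambda/\mu$ has properties (1), (2) and (3).
It remains to find such an $x$. By the {\em mass} of a set we mean the sum of $F$ over its primitive points.
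The parameter $\epsilon$, on which $F$ depends, is chosen last, before $T$ tends to infinity.

{\em Step} 2. Let $I_\fp$ be the sum of $I_\fP$ over the bad primes above $\fp$, and put
$\gamma(\fp)=\E I_\fp\leq1/2$. Let $h$ be the multiplicative function on square-free ideals prime to $\fM$ with $h(\fp)=\gamma(\fp)/(1-\gamma(\fp))$.
Put $G(R)=\sum_{|\fd|\leq R}h(\fd)$. By \cite[Thm.~1.1]{IK} there is $c>0$ with
\begin{equation}\label{G}
G(R)=c(\log R)^\kappa+O(1),\qquad G(R)\asymp\prod_{|\fp|\leq R}(1+h(\fp)).
\end{equation}
The constants in the second estimate are absolute for large $R$. Put $\cX'=\cX/G(N)$.
A sum of $O(\cL)$ negligible quantities is $o(\cX')$.

Selberg's weight is
$$\nu_R=\Big(\frac1{G(R)}\sum_{|\fd|\leq R}\ \prod_{\fp\mid\fd}\big(h(\fp)(1-I_\fp)-I_\fp\big)\Big)^2,$$
where $\fd$ is square-free and prime to $\fM$. It has level $R^2$, and it equals $1$ at points with no bad prime of norm at most $R$.
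The factors in the product are independent, with mean $0$ and variance $h(\fp)$.
When $I_\fp=1$, the terms $\fd$ and $\fd\fp$ cancel if both are present. Therefore
$$\E\nu_R=\frac1{G(R)},\qquad \E(I_\fp\nu_R)\leq\gamma(\fp)\,\frac{G(R)-G(R/|\fp|)}{G(R)^2}.$$

Let $0<\eta<1/3$. Call $x$ {\em sifted} if no bad prime of norm at most $N^\eta$ divides it.
For $R=N^\eta$, the weight $\nu_R(1-\sum_{|\fp|\leq R}I_\fp)$ has level $N^{3\eta}$ and is at most the indicator function of the sifted points.
By Corollary~\ref{model}(1), (\ref{G}) and partial summation, the sifted points have mass at least
\begin{equation}\label{lower}
\big(\eta^{-\kappa}(1-\kappa H_\kappa)+o(1)\big)\cX',\qquad
H_\kappa=\int_0^1\frac{1-(1-u)^\kappa}u\,du=\sum_{m\geq1}\frac\kappa{m(m+\kappa)}.
\end{equation}

{\em Step} 3. Put $\vartheta(u)=(1-u)/2$ for $u\leq1$ and $\vartheta(u)=\min(u-1,2-u)/4$ for $1\leq u\leq2$.
Since $\kappa<1$, the integral
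$$\cJ(\eta,\kappa)=\int_\eta^2\min(\eta,\vartheta(u))^{-\kappa}\,\frac{du}u$$
is finite. We claim that for any $\delta>0$, if $\epsilon$ is small and $T$ is large,
the sifted points divisible by a bad prime in $\cB_j$ have mass at most
\begin{equation}\label{upper}
(\kappa_j\cJ(\eta,\kappa)+\delta)\cX'.
\end{equation}

Fix a small $\rho>0$ and take $\epsilon$ small in terms of $\rho$.
First consider the primes $\fP\in\cB_j$ of norm $N^u$ with $\eta<u<2-\rho$ and $|u-1|>\rho$.
Divide them into dyadic blocks. On each block use the majorant $\nu_R\sum I_\fP$ with $R=N^{\min(\eta,\vartheta(u))-\epsilon}$.
Corollary~\ref{model} applies, by part (1) if $u<1$ and by part (2) if $u>1$.
As $|\fP|>R$, we have $\E(\nu_RI_\fP)=g(\fP)/G(R)$. These primes therefore contribute at most
$(\kappa_j\cJ(\eta,\kappa)+\delta/2)\cX'$.

Near $u=1$ and $u=2$ we have no level of distribution, and we use a second prime factor of $\iota_j(x)$.
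Consider the primes of $K_j$ of degree $1$ outside $\cB_j$ with $N^{2\rho}<|\fP|\leq N^{\eta/4}$.
Let $\cG$ be a maximal set of them lying over distinct primes $\fp$.
Put $g'(\fp)=g(\fp)/(1-\gamma(\fp))$ and
$$\sigma=\sum_{\fP\in\cG}g'(\fp)\asymp\log(1/\rho),\qquad W=\sum_{\fP\in\cG}\big(I_\fP-g'(\fp)(1-I_\fp)\big).$$
Here and in the rest of this step the implied constants do not depend on $\rho$.
Conditionally on all the $I_\fp$, the terms of $W$ are independent, with mean $0$ and variance at most $g'(\fp)$.
So $\E(\nu_RW^2)\leq\sigma/G(R)$. Take $R=N^{\eta/4}$, so that $\nu_RW^2$ has level $N^\eta$.
At a sifted point with no prime in $\cG$ this weight equals $\sigma^2$. Such points thus have mass $O(\cX'/\log(1/\rho))$.

The other points are divisible by some $\fP'\in\cG$. They cannot have a bad prime in $\cB_j$ with $u\geq2-\rho$, because
$\iota_j(x)$ has norm $O(N^2)$. If $|u-1|\leq\rho$, the modulus $\fa=\{\fP,\fP'\}$ satisfies $N^{1+\rho}\leq|\fa|\leq N^{3/2}$.
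Corollary~\ref{model}(2) then applies, in dyadic blocks, to $\nu_R\sum_\fa I_\fa$ with $R=N^{\rho/5}$.
It bounds the mass of these points by $O(\rho^{1-\kappa}\log(1/\rho)\cX')$. Taking $\rho$ small we obtain (\ref{upper}).

{\em Step} 4. In case (A) let $\eta$ tend to $1/3$. By (\ref{lower}) and (\ref{upper}) it is enough to check that
$\kappa(H_\kappa+3^{-\kappa}\cJ(1/3,\kappa))<1$ for $\kappa=3/10$.
On $[1/3,1]$ expand $1/u$ in powers of $1-u$. On $[1,2]$ use $1/u+1/(3-u)\leq3/2$. This gives
$$3^{-\kappa}\cJ(1/3,\kappa)\leq\sum_{m\geq1}\frac{(2/3)^m}{m-\kappa}+\frac{3\,(8/3)^\kappa}{4(1-\kappa)}.$$
The series is at most $\frac{20}{21}+\frac{20}{17}(\log3-\frac23)<1.461$, and the last term is less than $1.439$.
Also $H_\kappa\leq\frac3{13}+\frac3{10}(\frac{\pi^2}6-1)<0.425$. The total is less than $3.325<10/3$, which settles case (A).

{\em Step} 5. In case (B) we shall find $\eta$ and $c>0$, depending only on $L'$, such that the sifted points with no bad prime in $\cB_1$
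have mass at least $c\cX'$. Then (\ref{upper}) for $j\geq2$ finishes the proof, provided that
$\varepsilon(L')\cJ(\eta,1-1/2d)<c$. In this step the constants in $\gg$ depend only on $L'$ and on its subfields $K=K_1$ and $k$,
for which there are finitely many choices.

Let $\fa$ run over the moduli made of primes of $K$ that split completely in $L'$, with $N^{4/3}<|\fa|\leq N^{5/3}$.
For each $\fa$ choose an integral ideal of $L'$ of relative norm $\fa$ and write it as $\xi\fC$. Here $\xi$ is balanced, and
$\fC\supset O_{L'}$ belongs to a finite set of fractional ideals involving only primes above $\fM$.
To $y\in\fC$ attach the point $x$ with $\iota_1(x)=N_{L'/K}(\xi y)$. Give the pair $(\fa,y)$ the weight $w(y)F(x)$,
where $w$ is the function of Section~\ref{one} for $L'/K$.

Reject a pair at $\fp\nmid\fM$ if $y$ is not prime to $\fp$, or if $x$ is divisible by one of the $b(\fp)$ bad primes of
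$K_2\times\cdots\times K_r$ above $\fp$. We bound from below the weight of the pairs not rejected at any prime of norm at most $N^\eta$.
For this we use the lower bound weights of the fundamental lemma with level $N^{1/10d}$, and $\eta=1/(10ds)$ for a large absolute constant $s$.
In the resulting sum $F$ can be replaced by $F^\sharp$. Indeed, after dividing the range of $|\fa|$ into dyadic blocks
we can apply Proposition~\ref{disp}(2) with $\alpha=N_{L'/K}(\xi)$ and $\beta=N_{L'/K}(y)$, putting the conditions on $y$ into $c(\beta,\fe)$.

Now fix $\fa$. The variable $y$ runs over $\asymp N^2/|\fa|\geq N^{1/3}$ lattice points, and the congruence conditions are modulo
ideals of $L'$ of norm at most $N^{1/5+o(1)}$. So, as in Corollary~\ref{model}, each count is a product of local densities,
with relative error $O(z^{-1/2})$. For a number field $E\supset k$ put $V_E(\fp)=\prod_{\fP\mid\fp}(1-1/|\fP|)$.
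The values allowed for $\iota_1(x)$ at the places above $S$ are local norms, and are units at the finite places.
Hence these places contribute a factor of at least
$$\frac{\cX_0}{|\fa|}\prod_{\fp\mid\fM}\frac{V_{L'}(\fp)}{V_K(\fp)}.$$

Let $\fp\nmid\fM$ and let $y$ be a random unit modulo $\fp$. If $\fp\mid\fq(\fa)$, then modulo $\fp$ the point $x$ is non-zero and lies on no forbidden line.
Otherwise $\iota_1(x)$ is uniform on $(O_K/\fp)^*$, which consists of $|\fp|\pm1$ punctured lines.
The forbidden lines are the $b(\fp)$ bad ones and, if $|\fp|<z$, the $n$ kernels of the $\ell_i$.
The density of admissible $y$ at $\fp$ is therefore at least
$$V_{L'}(\fp)\Big(1-\frac{b(\fp)+n\,1_{|\fp|<z}}{|\fp|-1}\Big).$$
As $S$ contains all primes up to a large bound, the rejection sieve has dimension at most $2$ with absolute constants.
For the same reason the factors $1+O(|\fp|^{-2})$ have a product between $1/2$ and $2$.
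By Mertens' theorem for $L'$ and for $K$, the contribution of $\fa$ is
$$\gg\frac{\cX}{|\fa|\,\cL}\prod_{\fp\mid\fM}V_K(\fp)^{-1}\prod_{\fp\nmid\fM,\,|\fp|\leq N}\Big(1-\frac{b(\fp)}{|\fp|}\Big)
\gg\frac{\cX}{|\fa|}\prod_{\fp\nmid\fM,\,|\fp|\leq N}V_K(\fp)\Big(1-\frac{b(\fp)}{|\fp|}\Big).$$
By (\ref{G}) in dimension $1/d$, the sum of $1/|\fa|$ is $\gg\prod(1+1/|\fP|)$, over the primes of norm at most $N$ allowed in $\fa$.
So the surviving pairs have total weight $\gg\cX\prod_{|\fp|\leq N}(1-\gamma(\fp))\gg\cX'$.

Finally, $\iota_1(x)$ has at most $3/\eta$ prime factors of norm greater than $N^\eta$. For surviving pairs with a given $x$ there are thus boundedly many
choices of $\fa$ and of the ideal $y\fC^{-1}$. These determine $y$ up to a unit of relative norm $1$, and
boundedly many such units keep $y$ in the support of $w$. All these bounds depend only on $L'$.
So the points $x$ obtained have mass $\gg\cX'$. Such a point has no prime in $\cB_1$, and is then sifted, unless
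$\iota_1(x)$ is divisible by the square of a prime of norm greater than $N^\eta$. There are only $O(N^{2-\eta})$ exceptions. $\Box$

\medskip

\noindent{\bf Remark}. The constant $3/10$ is not the best that the method gives, but in Proposition~\ref{key} it cannot be replaced by $1/2$.
Take $k=\Q$, $n=0$, $\theta_1=\sqrt2$, and let $\cB_1$ consist of the primes above $p\equiv3\bmod4$.
Then (1), (3) and reciprocity force $\sum_{v\in S}\inv_v(-1,\tau_v^2-2)=0$, which fails for one of $\tau_\infty=0$ and $\tau_\infty=2$.

\section{Varieties fibred over the projective line}\label{fib}

For $\pi:X\to\P^1$ we write $\Brv(X)=\Br(X)\cap\pi^*\Br(k(\P^1))$. Let $m$ be a closed point of $\P^1$.
The absolute Galois group of $k(m)$ acts through a finite group on the geometric irreducible components of $X_m$ of multiplicity one.
As in the introduction, $\kappa_m$ is the proportion of elements of this group that fix no such component.
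It is zero if $X_m$ is split.

\begin{theorem}\label{main}
Let $X$ be a smooth, geometrically integral variety over a number field $k$. Let $\pi:X\to\P^1$ be a morphism
with geometrically integral generic fibre, each fibre of which has an irreducible component of multiplicity one.
Suppose that $\kappa_m=0$ for all closed points $m$ of degree at least $3$, and that one of the following holds.
\begin{enumerate}
\item[(A)] $\sum_{\deg m=2}\kappa_m\leq3/10$.
\item[(B)] There are a point $m_0$ of degree $2$ and a non-trivial finite Galois extension $L'/k(m_0)$,
over which $X_{m_0}$ acquires a geometrically integral component of multiplicity one, such that
$\sum_{\deg m=2,\ m\neq m_0}\kappa_m\leq\varepsilon(L')$.
\end{enumerate}
Then the closure of $\P^1(k)\cap\pi(X(\AA_k))$ in $\prod_v\P^1(k_v)$ contains $\pi\big(X(\AA_k)^\Brv\big)$.
\end{theorem}

{\em Proof.} The argument is that of \cite[Thm.~1.1]{CSS} and \cite[Thm.~3.1]{HSW}, with Proposition~\ref{key} as the arithmetic input.

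{\em Step} 1. Choose the coordinate $t$ so that the fibre at infinity is smooth and geometrically integral.
Let $M\subset\A^1$ be a finite set of closed points outside which all fibres have this property, and which contains $m_0$ in case (B).
Let the $e_i$ and $\theta_j$ represent its points of degree $1$ and $2$.
Let $L_i/k$ be a Galois extension over which the geometric components of $X_{e_i}$ are defined.
Let $\cB_j$ be the set of primes of $K_j$ whose Frobenius fixes no component of multiplicity one of $X_{\theta_j}$; its density is the defect.
In case (B) let $\theta_1$ represent $m_0$, and take instead for $\cB_1$ the primes that do not split completely in $L'$.

Let $S$ be a finite set of places which is large enough for Proposition~\ref{key} and contains the places at which we want to approximate.
Enlarge it so that the smooth locus of $\pi$ extends to a smooth scheme over $\P^1_{O_S}$ with the following two properties.
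Its fibres outside the closure of $M$ are geometrically integral, and along this closure the geometric components specialise
bijectively and compatibly with the Galois action. By the Lang--Weil estimate we may also assume that, for $\fp\notin S$,
every geometrically integral component of a fibre over a point of $\P^1(\F_\fp)$ has an $\F_\fp$-point.

{\em Step} 2. Let $(M_v)\in X(\AA_k)^\Brv$ and put $X^0=\pi^{-1}(\A^1\setminus M)$.
The classes $(\chi,t-e_i)$, for the characters $\chi$ of $\Gal(L_i/k)$, generate a finite subgroup of $\Br(X^0)$.
In case (B) we add the classes ${\rm cores}_{K_1/k}(\chi,t-\theta_1)$ for the characters of $\Gal(L'/K_1)$.
The intersection of this group with $\Br(X)$ lies in $\Brv(X)$.
After a small deformation of the $M_v$, Harari's formal lemma \cite[Cor.~2.6.1]{H} gives a finite set $S_1\supset S$ and
points $M_v\in X^0(k_v)$ for $v\in S_1$, unchanged for $v\in S$, such that the $\tau_v=\pi(M_v)$ satisfy
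(\ref{rec}), and in case (B) also (\ref{rec2}), with $S_1$ in place of $S$.

{\em Step} 3. Let $\tau$ be given by Proposition~\ref{key}. For $v\in S_1$, the implicit function theorem provides a point of $X_\tau(k_v)$ close to $M_v$.
Let $\fp\notin S_1$. If the reduction of $\tau$ is outside the closure of $M$, the fibre above it is geometrically integral.
Otherwise it defines a prime of degree $1$ of $k(m)$ for some $m\in M$. The Frobenius of this prime fixes a component of multiplicity one.
This follows from property (2) if $\deg m=1$, from property (3) if $\deg m=2$, and from $\kappa_m=0$ if $\deg m\geq3$.
In every case the reduced fibre has a smooth $\F_\fp$-point, which lifts to an integral point by Hensel's lemma.
Hence $X_\tau(\AA_k)\neq\emptyset$. $\Box$

\begin{cor}\label{proper}
In Theorem~\ref{main} suppose that $X$ is proper and that all but finitely many $k$-fibres satisfy the Hasse principle
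and weak approximation. Then $X(k)$ is dense in $X(\AA_k)^\Brv$.
\end{cor}

{\em Proof.} Deform the $M_v$ away from the exceptional fibres, so that $\tau$ avoids them too.
Then approximate, on $X_\tau$, the local points found in Step~3. $\Box$

\section{Norms as products of linear and quadratic polynomials}\label{five}

Let $K/k$ be an extension of odd prime degree $\ell$ whose normal closure $\tilde K$ has Galois group
$S_\ell$ or $\F_\ell\rtimes\F_\ell^*$. Let $P(t)$ be a non-zero polynomial whose irreducible factors have degree at most $2$.
Let $r$ be the number of its distinct monic irreducible quadratic factors, those with a root in $\tilde K$ being counted twice.
The number of linear factors plays no role in what follows.

\begin{cor}\label{norm}
If $r\leq3\ell/10$, then the smooth proper models of $N_{K/k}({\bf x})=P(t)$ satisfy the Hasse principle and weak approximation.
\end{cor}

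{\em Proof.} The statement is birationally invariant. Choose a model $\pi:X\to\P^1$ containing the affine variety
$N_{K/k}({\bf x})=P(t)\neq0$. The fibres away from infinity and the roots of $P$ are split.
Since $\pi$ has a section over $K$, every fibre has a component of multiplicity one.

Let $m$ be a quadratic root of $P$. Let $\sigma$ be an element of the Galois group of a large finite Galois extension of $k(m)$,
and let $E$ be its fixed field. If $\sigma$ does not act as an $\ell$-cycle on the embeddings of $K$, then
the degrees of the factors of $K\otimes_kE$ have greatest common divisor $1$. So $P(t)$ is a norm from $K\otimes_kE(t)$, and
$\pi$ has a section over $E$. This section meets $X_m$ at a smooth point, so $\sigma$ fixes a component of multiplicity one.
The proportion of $\ell$-cycles is $1/\ell$ in $\Gal(\tilde K/k)$, and at most $2/\ell$ in a subgroup of index $2$.
Hence condition (A) holds.

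Smooth compactifications of torsors under a norm torus of prime degree satisfy the Hasse principle and weak approximation,
by \cite[Props.~9.1, 9.5]{CS} and \cite[\S8]{San}. By Corollary~\ref{proper} it remains to show that $\Brv(X)$ consists of constant classes.
Let $A\in\Br(k(t))$ with $\pi^*A\in\Br(X)$. The residue of $A$ vanishes at every point with a split fibre.
At any other point $m$ it is killed by $K\otimes_kk(m)$, because of the section over $K$.
This is a non-Galois field extension of $k(m)$ of prime degree (note that $r=0$ if $\ell=3$), so the residue is zero.
Therefore $A\in\Br(k)$. $\Box$

\medskip

In the example of the introduction the only quadratic subfield of $\tilde K$ is $\Q(\sqrt{-7})$, so $r=2\leq21/10$.
Condition (B) allows us to impose a further equation which has defect $1/2$ at a quadratic point.

\begin{cor}
Let $a\in k^*$ and let $Q(t)$ be an irreducible quadratic polynomial. There is a constant $C$, depending only on $k$, $a$ and $Q$,
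with the following property. Let $K$ and $P$ be as above, with $Q\nmid P$ and $\ell\geq Cr$, and let $R(t)$ be any non-zero product of linear polynomials.
Then the Brauer--Manin obstruction is the only obstruction to the Hasse principle and weak approximation for the smooth proper models of
$$y_1^2-ay_2^2=Q(t)R(t)\neq0,\qquad N_{K/k}({\bf x})=P(t)\neq0.$$
\end{cor}

{\em Proof.} Take the fibre product over $\P^1$ of the smooth loci of the conic bundle and of the pencil used in Corollary~\ref{norm},
and compactify it. Let $m_0$ be the root of $Q$, and let $L'$ be a quadratic extension of $k(m_0)$ containing $\sqrt a$.
The fibre at $m_0$ is split by $L'$, and the other quadratic fibres have total defect at most $r/\ell$.
Corollary~\ref{proper} applies with $C=1/\varepsilon(L')$. $\Box$

\end{document}
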